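\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\f}{\mathbf}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diag}{diag}

\title{Critical statistics at the mobility edge of the Erd\H{o}s--R\'enyi graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
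We study the adjacency matrix of the Erd\H{o}s--R\'enyi graph on $N$ vertices with mean degree $b\log N$. For $b<\frac{1}{2(\log 4-1)}$ a mobility edge has been predicted in the tails of the spectrum, where the density of states is $N^{1/2+o(1)}$. We determine the scaling limit at this transition. In an explicit energy window of width $1/\log N$, the eigenvalues and the $\ell^\infty$-norms of the eigenvectors converge jointly to those of the critical Rosenzweig--Porter ensemble. The coupling constant is explicit and takes every positive value across the window. The limits interpolate between Poisson and GOE statistics. The result holds after a slight averaging of the energy, along a set of $N$ of logarithmic density one.
\end{abstract}

\section{Introduction}

Consider the Erd\H{o}s--R\'enyi graph $\G=\G(N,d/N)$ with $d=b\log N$ and $b>0$ constant. Write $A$ for its adjacency matrix and $H=A/\sqrt d$. This paper describes the eigenvalues and eigenvectors of $H$ at the energy where localization breaks down. We measure the localization of a vector by
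\[
q(\f u)=\frac{\norm{\f u}_\infty^2}{\norm{\f u}_2^2}.
\]

Alt, Ducatez and Knowles \cite{ADK20,ADK22} found the region of complete delocalization, $q(\f u)=N^{-1+o(1)}$. It is the whole spectrum if $b>b_*=1/(\log 4-1)$. If $b<b_*$, vertices of degree $\alpha d$ with $\alpha>2$ create eigenvalues near $\pm\alpha/\sqrt{\alpha-1}$ \cite{ADK19}, and the associated eigenvectors are concentrated around these hubs \cite{ADK20}. The extreme eigenvalues have Poisson statistics \cite{ADK21}. For $\mu<1/24$, each of the top $N^\mu$ nontrivial eigenvectors is localized at a single hub \cite{ADK23}. In the bulk $(-2,2)$, the statistics around a randomly chosen energy are those of the GOE \cite{BCHHK}.

Tarzia \cite{Tar} compared the hubs with the sites of a Rosenzweig--Porter matrix. He predicted that they begin to hybridize where the density of states reaches $N^{1/2+o(1)}$. Such an energy exists if $b<b_*/2$, and it is
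\[
E_c=\frac{\alpha_c}{\sqrt{\alpha_c-1}},\qquad\text{where}\quad b(\alpha_c\log\alpha_c-\alpha_c+1)=\frac12,\quad\alpha_c>2 .
\]
The results above do not decide whether the eigenvectors near $E_c$ are localized. We prove that there is a transition near $E_c$, find its location and width, and identify the critical statistics throughout the transition. Mobility edges have been established in a few other models, see e.g.\ \cite{ABL,LL}, and crossover statistics are known for one-dimensional models with a tuned parameter \cite{KVV,GR}. We know of no earlier derivation of the critical statistics at a mobility edge of a sparse random graph.

For a real symmetric matrix $M$ with eigenvalues $\lambda_i$ and orthonormal eigenvectors $\f u_i$, set $\Pi(M)=\sum_i\delta_{(\lambda_i,q(\f u_i))}$. Point processes carry the vague topology. The \emph{Rosenzweig--Porter matrix} \cite{RP} with coupling $t\ge0$ is
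\[
M_{n,t}=\diag(v_1,\dots,v_n)+t\,G_n .
\]
Here the $v_i$ are independent and uniform on $[-n/2,n/2]$, and $G_n$ is an independent GOE matrix whose off-diagonal entries have variance one. If $t$ is a small positive power of $n$, it has GOE statistics \cite{LSY} and non-ergodic delocalized eigenvectors \cite{KKCA,SW}. Constant $t$ is its critical point; see \cite{KS} for the unitary version.

Two functions of the energy determine the coupling for the graph. For $E>2$ define $m\in(0,1)$ by $m+1/m=E$, and put
\[
\alpha=1+m^{-2},\qquad Z=\frac{\alpha-2}{2(\alpha-1)},\qquad \bar g=m+\frac{m^5}{(1-m^2)d},\qquad r_*=\Bigl\lceil\frac{\log N}{\log d}\Bigr\rceil .
\]
Note that $\alpha m=E$. Let $\gamma_s$ be the centred Gaussian density of variance $s$. The \emph{density of hub energies} $\varrho$ and the \emph{tunnelling amplitude} $\sigma$ are
\begin{equation}\label{eq:rho}
\varrho(E)=d\sum_{k\ge0}e^{-d}\frac{d^k}{k!}\,\gamma_{\alpha m^6}(dE-k\bar g),\qquad
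\sigma(E)=\frac{\alpha\, m^{r_*-1}}{\sqrt{(1-m^2)N}} .
\end{equation}
We let $N\to\infty$ in such a way that $N$ is not comparable to an integer power of $d$:
\begin{equation}\label{eq:generic}
d^{r_*-1}\ll N\ll d^{r_*}.
\end{equation}
This holds along a set of integers of logarithmic density one.

\begin{theorem}\label{thm:main}
\begin{enumerate}[label=(\roman*)]
\item For each constant $t\ge0$, the process $\Pi(M_{n,t})$ converges in law as $n\to\infty$. Call the limit $\mathcal P_t$.
\item Let $0<b<b_*/2$ and $\kappa>0$ be constant, and assume \eqref{eq:generic}. Suppose that $E\to E_c$ and
\[
N\varrho(E)\sigma(E)\to t\in[0,\infty).
\]
Let $\lambda$ be independent of $\G$ and uniform on $[E-\eta,E+\eta]$, where $N^{-1/2+\kappa}\le\eta\ll1/\log N$. Then the eigenvalues $\lambda_i$ and eigenvectors $\f u_i$ of $H$ satisfy
\[
\sum_i\delta_{(N\varrho(E)(\lambda_i-\lambda)/Z,\;q(\f u_i)/Z)}\longrightarrow\mathcal P_t\qquad\text{in law.}
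\]
\end{enumerate}
\end{theorem}

By Stirling's formula, $N\varrho\sigma\asymp1$ precisely when
\[
d(\alpha\log\alpha-\alpha+1)+\frac{r_*}{2}\log(\alpha-1)=\frac12\log(Nd)+O(1).
\]
Hence the transition occupies a window of width $\asymp1/\log N$, lying at distance $\asymp1/\log\log N$ below $E_c$, and every $t>0$ is attained. The process $\mathcal P_0$ is Poisson with all marks equal to $1$, which corresponds to localization at a single hub. As $t\to\infty$ the eigenvalues of $\mathcal P_t$ converge to the GOE bulk process (Remark \ref{rem:goe}). Condition \eqref{eq:generic} ensures that two typical hubs are joined by many shortest paths, and this makes their coupling Gaussian. We do not treat the remaining values of $N$, nor a deterministic $\lambda$.

As in \cite{ADK23}, we start by deleting the hubs. We then express the spectrum near $E$ through an effective matrix indexed by the resonant hubs. Three main ingredients are needed. First, the entries of a typical column of the Green function are distributed as on the $d$-regular tree, with relative error $o(1)$, even at distances comparable to the diameter of $\G$. This gives $\sigma$, which a second moment computation would miss by a factor $m^{r_*}$. Second, adding a few suitably placed edges shifts the energy of one hub, barely affects the rest of the effective matrix, and is statistically undetectable. Hence the energies are asymptotically independent of the couplings. Third, a multiscale elimination in the spirit of \cite{FS} shows that matrices with this independence have universal critical statistics, although their entries may be dependent and heavy-tailed.

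\paragraph{Notation.} We put $L=\log N$. Anything not called constant may depend on $N$, and $c,C$ are positive constants. \emph{High probability} means $1-o(1)$, and \emph{very high probability} means $1-O(N^{-10})$. The minor $M^{(U)}$ is obtained by deleting the rows and columns in $U$. Inverses of minors are extended by zero. We write $\norm\cdot$ for the Euclidean or operator norm, and $\norm\cdot_\HS$ and $\norm\cdot_1$ for the Hilbert--Schmidt and trace norms. The concentration inequalities we use are in \cite{BLM}.

\section{Conditional universality for matrices with random diagonal}

We first state a version of Theorem \ref{thm:main} for general matrices, and then apply it to the graph.

Let $\Lambda\to\infty$, and let $X$ be a random finite set with $|X|/\Lambda\to1$ in probability. Let $a\in\mathbb R^X$ be random, and let $T$ be a random real symmetric matrix on $X$ with zero diagonal. For $K\le\Lambda$, form $X_K$ by keeping each element of $X$ independently with probability $K/\Lambda$. Let $\delta>0$ be the absolute constant of Lemma \ref{lem:step} below. We make three assumptions.
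\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} After one event of probability $o(1)$ is discarded, for each $2\le K\le\Lambda$ the bounds
\begin{equation}\label{eq:T}
\sum_{i,j}T_{ij}^2\le K^{2+\delta},\qquad\sum_h\sum_{i\ne j}T_{ih}^2T_{hj}^2\le K^{3+\delta},
\end{equation}
with indices in $X_K$, fail with probability at most $CK^{-c}$.
\item\label{A2} For each constant $k$, the entries of $T$ between $k$ uniformly chosen distinct elements of $X$ converge in law to independent $\mathcal N(0,t^2)$ variables.
\item\label{A3} With high probability, $\sum_i\min(1,a_i^2/\Lambda^2)\le\Lambda^\delta$.
\end{enumerate}
Let $\mathcal R_K$ be the symmetric matrix whose diagonal entries are the points of a unit Poisson process on $[-K/2,K/2]$, and whose entries above the diagonal are independent $\mathcal N(0,t^2)$ variables.

\begin{proposition}\label{pro:univ}
Assume \ref{A1}--\ref{A3}. Given $(X,T,a)$, let $V_i$, $i\in X$, be independent and uniform on $[-\Lambda/2,\Lambda/2]$. Put $\cH=\diag(V+a)+T$ and $w=\diag(1+|V+a|)$.
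\begin{enumerate}[label=(\roman*)]
\item With high probability, $\norm{w^{1/2}\cH^{-1}w^{1/2}}\le\Lambda^{1/4}$.
\item For each large constant $K$ there is a matrix $\cH_K$, indexed by a subset of $X$ and converging in law to $\mathcal R_K$, such that
\[
\P\bigl(\norm{\cH^{-1}-\cH_K^{-1}}>CK^{-c}\bigr)\le CK^{-c}+o(1).
\]
\end{enumerate}
\end{proposition}

The proof is in Section \ref{sec:rg}.

\subsection{Critical statistics of the graph -- proof of Theorem \ref{thm:main}}

We may take $\kappa$ small. We then fix $\eps>0$ much smaller than $\kappa\delta$. Constants may depend on $\eps$, but in $N^{C\eps}$ and $N^{C\kappa}$ the constant $C$ depends only on $b$. Put $\Delta=1/(N\varrho(E))$, so that $\Delta=N^{-1/2+o(1)}$ and $\sigma/\Delta\to t$.

A \emph{hub} is a vertex of degree at least $D=\lfloor(\alpha_c-\eps)d\rfloor$, and $W$ is the set of hubs. A given vertex has degree at least $D-2$ with probability at most $N^{-1/2+C\eps}$.

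\begin{lemma}\label{lem:gap}
With very high probability $\G$ is \emph{good}, in the following sense. All degrees are at most $C_0d$, for a constant $C_0$. At most $N^{2/3}$ vertices have degree at least $D-2$. The largest eigenvalue of $H^{(W)}$ exceeds $\sqrt d/2$, and all others are below $E_c-c$.
\end{lemma}

This is proved in Appendix \ref{app}. Let $R(z)=(z-H^{(W)})^{-1}$ and $R=R(E)$. If the spectral statement of Lemma \ref{lem:gap} fails we set $R=0$, so that always $\norm R\le C$.

Let $S_x$ be the set of neighbours of $x$, and $\f s_x=d^{-1/2}\f 1_{S_x}$. A hub $h$ is \emph{regular} if $|S_h|\le C_0d$ and $S_h\cap W=\emptyset$. Its \emph{energy} is
\[
V_h=\frac1\Delta\Bigl(\frac1d\sum_{y\in S_h}R_{yy}-E\Bigr).
\]
For $\Lambda\in[N^\kappa,2N^\kappa]$, let $X$ be the set of regular hubs with $|V_h|\le\Lambda/2$. We call them \emph{resonant}.

Both $\varrho$ and $\sigma$ change by a factor $1+o(1)$ when $E$ changes by $o(1/L)$. After subdividing $[E-\eta,E+\eta]$, we may therefore assume from now on that $\eta=\sqrt\Lambda\,\Delta$.

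Let $\wt R=(\lambda-H^{(X)})^{-1}$. Schur's complement formula gives
\begin{equation}\label{eq:schur}
\Delta(H-\lambda)^{-1}=\Psi\cH^{-1}\Psi^*-\Delta\wt R,\qquad
\cH_{hh'}=\frac{\scal{\f s_h}{\wt R\f s_{h'}}-\lambda\delta_{hh'}}{\Delta}\quad(h,h'\in X),
\end{equation}
where $\Psi$ has columns $\f e_h+\wt R\f s_h$. Define $a$ and the off-diagonal matrix $T$ by $\cH=\diag(V+a)+T$. Let $\Psi_0$ have columns $\f e_h+R\f s_h$, and put $\xi_h=\norm{(\wt R-R)\f s_h}$.

\begin{proposition}\label{pro:hubs}
We have $|X|/\Lambda\to1$ in probability, and \ref{A1}--\ref{A3} hold. With high probability, $\sum_{h\in X}\xi_h^2\le N^{C\eps}$ and
\[
\Delta\norm{\wt R}+\norm{Z\Psi_0^*\Psi_0-1}+\max_{h\in X}\norm{R\f s_h}_\infty=o(1).
\]
\end{proposition}

\begin{proposition}\label{pro:dec}
For a suitable $\Lambda\in[N^\kappa,2N^\kappa]$, the collection $\cQ=(X,V,a,T,\xi)$ can be coupled with a copy in which $V$ has been replaced by independent uniform variables on $[-\Lambda/2,\Lambda/2]$, so that with high probability the sets $X$ agree and all entries differ by at most $\Lambda^{-3}$.
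\end{proposition}

We prove these propositions in Sections \ref{sec:hubs} and \ref{sec:dec}, after deducing the theorem from them. We use the estimates of Wegner and Minami (see \cite{CGK}). If $M$ is a fixed symmetric $n\times n$ matrix and the $v_i$ are independent with densities at most $1/K$, then for every interval $J$
\begin{equation}\label{eq:minami}
\P\bigl(M+\diag(v)\text{ has at least $j$ eigenvalues in }J\bigr)\le C(n|J|/K)^j,\qquad j=1,2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:minami}, the number of eigenvalues of $\mathcal R_K$ in a bounded interval, and the inverse of their smallest gap, are tight uniformly in $K$. So closeness of the inverses in norm implies closeness of these eigenvalues and their eigenvectors. In Proposition \ref{pro:univ}, the Prokhorov distance between the laws of $\Pi(\cH)$ and $\Pi(\mathcal R_K)$ therefore vanishes as $\Lambda\to\infty$ and then $K\to\infty$. The matrix $M_{n,t}$ satisfies the assumptions with $\Lambda=n$. Thus the laws of $\Pi(\mathcal R_K)$ form a Cauchy sequence, and $\Pi(M_{n,t})$ converges to their limit. This proves (i).

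For (ii), apply Proposition \ref{pro:univ} to the copy from Proposition \ref{pro:dec}. In this copy, averaging over $V$ gives $\sum_h\xi_h^2/w_h\le N^{C\eps}/\Lambda$ with high probability. The two matrices $\cH$ differ in norm by $O(\Lambda^{-2})$, so all these conclusions also hold for the matrix in \eqref{eq:schur}. Consequently
\[
\norm{\Psi\cH^{-1}\Psi^*-\Psi_0\cH^{-1}\Psi_0^*}\le C\norm{(\Psi-\Psi_0)w^{-1/2}}_\HS\,\Lambda^{1/4}=o(1).
\]
By Proposition \ref{pro:hubs}, $\sqrt Z\Psi_0$ is within $o(1)$ of an isometry $\mathcal U$. Hence, with probability $1-CK^{-c}-o(1)$,
\[
\norm{Z\Delta(H-\lambda)^{-1}-\mathcal U\cH_K^{-1}\mathcal U^*}\le CK^{-c}+o(1).
\]
Moreover $q(\mathcal U\f v)=Zq(\f v)+o(1)$ for vectors $\f v$ with boundedly many nonzero entries, because $\norm{R\f s_h}_\infty=o(1)$. Let $N\to\infty$ and then $K\to\infty$.
\end{proof}

\section{Elimination of non-resonant sites and proof of Proposition \ref{pro:univ}}\label{sec:rg}

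\begin{lemma}[One step]\label{lem:step}
Let $\delta>0$ be a small absolute constant, $K$ large and $B=K^\delta$. Let $T$ and $a$ be deterministic and indexed by at most $2K$ sites. Assume \eqref{eq:T} and $\sum_i\min(1,a_i^2/K^2)\le B^{20}$. Let the $v_i$ be independent and uniform on $a_i+[-K/2,K/2]$. Put $\cH=\diag(v)+T$ and $w=\diag(1+|v|)$. For $K^{1/4}\le k\le K^{1/2}$ set
\[
I=\{i:|v_i|\le k/2\},\qquad a_i'=-\sum_{h\notin I}\frac{T_{ih}^2}{v_h},\qquad \cH'=\diag(v+a')_{II}+T_{II}.
\]
Then with probability $1-C/B$,
\[
\norm{w^{1/2}\cH^{-1}w^{1/2}}\le K^{1/100},\qquad\norm{\cH^{-1}-\cH'^{-1}}\le K^{-1/20},\qquad\sum_{i\in I}|a_i'|\le B^3k .
\]
If $\max|T_{ij}|\le B$, the second bound also holds with $a'$ omitted from $\cH'$.
\end{lemma}

\begin{proof}
All constants in this proof are absolute. For the moment allow any $1\le k\le K^{1/2}$. Put $O=I^c$ and $g_h=\f 1_{h\in O}/v_h$. Direct integration gives
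\begin{equation}\label{eq:g}
\E g_h^2\le\frac{C}{Kk},\qquad\E|g_h|+\E\frac1{w_h}\le\frac{C\log K}{K},\qquad|\E g_h|\le\frac{C\log K}K\min\Bigl(1,\frac{|a_h|}K\Bigr).
\end{equation}
Let $Q_{ij}=\sum_hT_{ih}g_hT_{hj}$ for $i\ne j$, and $Q_{ii}=0$. Then $Q_{ij}$ is independent of $v_i,v_j$, and $a_i'$ is independent of $v_i$. Bounding the variance by \eqref{eq:g} and the mean by Cauchy--Schwarz, we get $\E Q_{ij}^2\le B^C(Kk)^{-1}\sum_hT_{ih}^2T_{hj}^2$. Also $\sum_i\E|a_i'|\le B^2K$, which gives the last claim by Markov's inequality. The event $|v_i+a_i'|\le|v_i|/B^3$ has probability at most $4\E|a_i'|/(B^3K)$. Hence with probability $1-C/B$,
\begin{equation}\label{eq:three}
\norm{w^{-1/2}Tw^{-1/2}}\le B^2,\qquad\norm{w^{-1/2}Qw^{-1/2}}\le\frac{B^C}{\sqrt k},\qquad|v_i+a_i'|\ge\frac{|v_i|}{B^3}\ \text{ for all }i .
\end{equation}
On $O$ we have the identity
\[
\cH_{OO}(1-v^{-1}T_{OO})=\diag(v+a')_{OO}-Q_{OO}.
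\]
Suppose $k\ge B^{C_1}$ with $C_1$ large. By \eqref{eq:three} the right side can be inverted by a Neumann series, and $G=(\cH_{OO})^{-1}$ satisfies $\norm{w^{1/2}Gw^{1/2}}\le B^C$. Since $GT_{OI}=v^{-1}T_{OI}-GQ_{OI}$, block inversion reads
\begin{equation}\label{eq:block}
\cH^{-1}=G+(1_I-GT_{OI})\,\mathcal S^{-1}(1_I-T_{IO}G),\qquad\mathcal S=\cH'-Q_{II}+T_{IO}GQ_{OI}.
\end{equation}

First take $k=B^{C_1}$. At most $16B^{20}$ sites have $|a_i|>K/4$, and with probability $1-C/B$ none of them lies in $I$. Given such an $I$ and $v|_O$, the variables $v|_I$ are independent and uniform on $[-k/2,k/2]$, and $\mathcal S-\diag(v)_{II}$ is fixed. By \eqref{eq:minami}, $\norm{\mathcal S^{-1}}\le B$ with probability $1-C/B$. Now \eqref{eq:block} gives $\norm{w^{1/2}\cH^{-1}w^{1/2}}\le B^C$, and the first claim follows.

Next take $k$ as in the statement. The matrices $G$, $GT_{OI}w^{-1/2}$ and $w^{-1/2}(\mathcal S-\cH')w^{-1/2}$ all have norm at most $B^Ck^{-1/2}$. Since $\mathcal S^{-1}=(\cH^{-1})_{II}$, we also have $\norm{w^{1/2}\mathcal S^{-1}w^{1/2}}\le B^C$. Thus $\norm{\cH^{-1}-\cH'^{-1}}\le B^CK^{-1/8}$. Finally, if $\max|T_{ij}|\le B$, then \eqref{eq:g} gives $\E(a_i')^2\le B^C/k$. In that case $\diag(a')$ is estimated in the same way as $Q$.
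\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:univ}]
Part (i) follows from Lemma \ref{lem:step} at scale $\Lambda$. For (ii), choose scales $\Lambda=K_0>K_1>\dots>K_l=K$ with $K_1\in[\Lambda^{1/4},\Lambda^{1/2}]$ and $K_{j+1}=K_j^{1/2}$ for $j\ge1$. Apply the lemma successively, with $(K_j,K_{j+1})$ in place of $(K,k)$.

At step $j$, each site with $|a_i|\le K_j/4$ is kept independently with probability exactly $K_{j+1}/K_j$. Given that it is kept, its variable $v_i$ is uniform on $[-K_{j+1}/2,K_{j+1}/2]$. There are at most $16K_j^{20\delta}$ other sites. So, up to probability $CK_j^{-c}$, the kept set is an independent thinning of the previous one, and \ref{A1} provides \eqref{eq:T} at the next scale. The new shifts $a'$ do not depend on the kept variables. They satisfy the hypothesis of the next step because $K_j^{3\delta}\le K_{j+1}^{20\delta}$. The errors and failure probabilities add up to $CK^{-c}$.

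By \ref{A2}, at the constant scale $K_{l-1}=K^2$ we have $\max|T_{ij}|\le K^{2\delta}$ with probability $1-CK^{-c}-o(1)$. Hence we may omit $a'$ in the last step. The resulting matrix converges to $\mathcal R_K$, again by \ref{A2}.
\end{proof}

\begin{remark}\label{rem:goe}
For $M_{n,t}$ this proof is uniform in $t\le K^{\delta/10}$. So, as $t\to\infty$, the law of $\mathcal P_t$ is within $o(1)$ of that of $\Pi(M_{n,t})$ with $n=\lceil t^C\rceil$ and $C$ large. The eigenvalues of this matrix near $0$ converge to the GOE bulk process of unit density, by the fixed energy universality of Dyson Brownian motion \cite{LSY}.
\end{remark}

\section{The Green function of the graph without hubs}\label{sec:green}

Lemma \ref{lem:gap} and the results of this section remain valid, with the same proofs, if one or two vertices are deleted or the mean degree is changed by $O(N^{-1/4})$.

Let $R^x$ be the matrix $R$ for the graph $\G-x$. If both graphs are good, $R-R^x$ has rank $O(L)$. Call $x$ \emph{ordinary} if, in addition, neither $x$ nor any of its neighbours is a hub. This fails with probability at most $N^{-1/2+C\eps}$. For ordinary $x$,
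\begin{equation}\label{eq:cavity}
R_{xx}=\frac1{E-\scal{\f s_x}{R^x\f s_x}},\qquad R\f e_x=R_{xx}(\f e_x+R^x\f s_x),\qquad R-R^x=\frac{R\f e_x\f e_x^*R}{R_{xx}} .
\end{equation}
The spectral measure of $H^{(W)}$ at a uniformly chosen vertex tends to the semicircle law. Together with Lemma \ref{lem:gap}, this shows that in probability
\begin{equation}\label{eq:sc}
R_{11}-m\to0,\qquad(R^2)_{11}-\frac{m^2}{1-m^2}\to0 .
\end{equation}

\begin{lemma}[Concentration]\label{lem:conc}
\begin{enumerate}[label=(\roman*)]
\item Let $f$ be $1$-Lipschitz. The probability that $\G$ is good and $|N^{-1}\sum_yf(R_{yy})-\E f(R_{11})|>L^3N^{-1/2}$ is at most $e^{-L^2}$.
\item Let $\mathcal F$ be a function of symmetric matrices. Suppose that on matrices of norm $O(1)$ we have $|\mathcal F|+\norm{\nabla\mathcal F}_\HS^2\le N^{1+o(1)}$, and that the Hessian with respect to $\norm\cdot_\HS$ has norm at most $N^{o(1)}$. Then
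\[
\operatorname{Var}\mathcal F(R)\le\sum_x\E|\mathcal F(R)-\mathcal F(R^x)|^2\le N^{3/2+C\eps}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Use the vertex exposure decomposition of $\G$ into $N$ independent blocks. If two good graphs differ in $k$ blocks, their matrices $R$ differ by rank $O(kL)$, hence by $O(kL)$ in trace norm. So the average in (i) is $O(L/N)$-Lipschitz on good graphs. Extend it to a Lipschitz function of all graphs and apply McDiarmid's inequality.

The first bound in (ii) is the Efron--Stein inequality. For ordinary $x$ we have $|R_{xx}|\ge c$, and \eqref{eq:cavity} gives $|\mathcal F(R)-\mathcal F(R^x)|\le C|(R\,\nabla\mathcal F(R)\,R)_{xx}|+N^{o(1)}$. The squares add up to $N^{1+o(1)}$. For the other $x$, the rank bound shows that the difference is at most $N^{1/2+o(1)}$ with very high probability.
\end{proof}

\subsection{Diagonal entries}

\begin{proposition}[Local limit theorem]\label{pro:llt}
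With very high probability the following holds for every set $\Omega$ containing all but $2N^{2/3}$ vertices. Let $y_1,\dots,y_k$ be independent and uniform in $\Omega$, with $k\asymp d$, and put $\Sigma_k=\sum_{i\le k}(R_{y_iy_i}-\bar g)$. For each constant $\beta$ and each interval $J\ni x$ with $N^{-1/2+\eps}\le|J|\le1/L$,
\[
\frac{\P(\Sigma_k\in J\mid\G)}{|J|}=\gamma_{km^6/d}(x)+o(1),\qquad\frac{\P(\Sigma_k\in J\mid\G)}{|J|}\le C_\beta e^{-\beta|x|}.
\]
\end{proposition}

\begin{proof}
Let $\nu$ be the empirical law of the diagonal entries of $R^1$. Put $\varphi(\theta)=\E e^{i\theta R_{11}}$ and $\theta_*=N^{1/2-\eps/2}$. By Lemma \ref{lem:conc}(i) and a net argument, the following holds with very high probability. The first three moments of $\nu$ are within $N^{-c}$ of those of $R_{11}$, and $|\hat\nu-\varphi|\le N^{-c}$ on $[-\theta_*,\theta_*]$. The same is true of the law of $R_{y_1y_1}$, for all $\Omega$.

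The off-diagonal part of $\scal{\f s_1}{R^1\f s_1}$ has second moment at most $L^C/N$. Put $\psi(x)=1/(E-x)$. By \eqref{eq:cavity}, outside an event of probability $N^{-c}$,
\begin{equation}\label{eq:rde}
R_{11}=\psi\Bigl(\frac1d\sum_{i\le n}g_i\Bigr)+\mathcal E,\qquad\E|\mathcal E|\le L^CN^{-1/2},
\end{equation}
where $n$ is Poisson with mean $d$ and the $g_i$ are independent samples of $\nu$. By \eqref{eq:sc} and Bernstein's inequality, we may assume that $n/d$ and the argument of $\psi$ are within a small constant of $1$ and $m$, respectively. Taylor expansion gives $\E R_{11}=\psi(\E R_{11})+(m^5+o(1))/d$. Since $\psi(m)=m$ and $\psi'(m)=m^2$, we obtain
\begin{equation}\label{eq:mom}
\E R_{11}=\bar g+o(1/d),\qquad\operatorname{Var}R_{11}=\frac{m^6+o(1)}d,\qquad\E|R_{11}-\bar g|^3\le Cd^{-3/2}.
\end{equation}
In particular $|\varphi(\theta)|\le e^{-c\theta^2/d}$ for $0\le\theta\le c\sqrt d$.

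For $c\sqrt d\le\theta\le d^{3/4}$, linearize \eqref{eq:rde} in $n-d$. This gives $|\varphi(\theta)|\le e^{-c\theta^2/d}+C\theta/d$. For $d^{3/4}\le\theta\le d^{5/4}$, condition on $n$ and linearize in $\sum_i(g_i-\bar g)$. This gives $|\varphi(\theta)|\le e^{-c\theta^2/d^2}+C\theta/d^2$. Therefore $|\varphi|\le1-cd^{-1/2}$ on $[cd^{1/4},d^{5/4}]$.

For $d^{5/4}\le\theta\le\theta_*$, multiply $e^{i\theta\psi}$ by a smooth cutoff around $m$. The Fourier transform of the product is bounded. By integration by parts it is $O((\theta+|u|)^{-2})$ at frequencies $u\notin[c\theta,C\theta]$. Inserting this into \eqref{eq:rde} yields
\[
|\varphi(\theta)|\le C\theta\sup_{c\theta\le u\le C\theta}\bigl(|\varphi(u/d)|+N^{-c}\bigr)^{d/2}+C/\theta+N^{-c}.
\]
This gives $|\varphi(\theta)|\le1/d$, first for $\theta\le d^3$ and then, by induction, for all $\theta\le\theta_*$.

By these bounds and \eqref{eq:mom}, the characteristic function of $\Sigma_k$ is within $o(1)$ of $e^{-km^6\theta^2/2d}$ in $L^1[-\theta_*,\theta_*]$. Bound $\f 1_J$ above and below by the Beurling--Selberg functions, which have Fourier support in $[-\theta_*,\theta_*]$ and $L^1$-error $O(1/\theta_*)=o(|J|)$. This proves the first claim. For the second, split the sum into two halves. One of them has modulus at least $(|x|-1)/2$, and each has bounded exponential moments by \eqref{eq:mom}. Condition on this half and apply the first claim to the other.
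\end{proof}

\subsection{Off-diagonal entries}

Fix $p\in(1,2)$, close to $2$ in terms of $\delta$. Put
\[
\Phi(x)=(1+x^2)^{p/2}-1,\qquad\Phi_*(x)=4\Phi(x)-\Phi(2x)\asymp\min(x^4,|x|^p).
\]
For a vector $f$ write $\Phi[f]=\sum_v\Phi(f(v))$, and similarly for $\Phi_*$. We compare a column of $R$ with its counterpart on the regular tree through
\[
F_y(\theta)=\Phi[\theta R\f e_y],\qquad\cT(\theta)=\sum_{r\ge0}d^r\,\Phi(\theta m^{r+1}d^{-r/2}).
\]
Take $\theta=u/(\sigma d)$ with $u$ constant. The argument of $\Phi$ in the $r$-th term is of order $m^{r+2-r_*}(N/d^{r+2})^{1/2}$. By \eqref{eq:generic}, $\Phi$ is asymptotically quadratic in the terms with $r\ge r_*-2$. The other terms are negligible since $\Phi(x)\le|x|^p$. Hence
\begin{equation}\label{eq:var}
\frac{\alpha^2d^2}N\,\cT\Bigl(\frac u{\sigma d}\Bigr)\to\frac p2u^2 .
\end{equation}
For $0<\theta\le2/(\sigma d)$ we thus have $\cT(\theta)\le CN/d^2$. In this range also $\cT(\theta)=\theta^2N^{o(1)}$.

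\begin{proposition}[Tree profile]\label{pro:profile}
Let $0<\theta\le2/(\sigma d)$. With probability at least $1-N^{-1/6}$,
\[
\frac1N\sum_yF_y(\theta)=(1+o(1))\cT(\theta),\qquad\frac1N\sum_yF_y(\theta)^2\le C\cT(\theta)^2,
\]
and $F_y(\theta)=(1+o(1))\cT(\theta)$ for all but $o(N)$ vertices $y$.
\end{proposition}

The proof rests on the next lemma. Call a list $y_1,\dots,y_k$ of random vertices \emph{spread} if $k\le C_0d$, the $y_i$ are independent, and $\P(y_i=y)\le C/N$ for all $i$ and $y$.

\begin{lemma}[Additivity]\label{lem:add}
Let $G$ be a fixed symmetric matrix with $\norm G\le C$, and let $\theta\le N^{1/2+o(1)}$. Put $M_j=N^{-1}\sum_y\Phi[\theta G\f e_y]^j$. For a spread list, $f=\sum_iG\f e_{y_i}$ satisfies
\begin{align}
\E\,\Phi[\theta f]^2&\le C(d^2M_1^2+dM_2)+N^{-1/3}\theta^4,\label{eq:add1}\\
\E\sup_{|u|\le C\theta}\Bigl|\Phi[uf]-\sum_i\Phi[uG\f e_{y_i}]\Bigr|&\le Cd^2M_2/N+N^{-1/3}\theta^2.\label{eq:add2}
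\end{align}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{pro:profile}]
Put $\mu_j(\theta)=\E F_1(\theta)^j$ and $\theta'=\theta m/\sqrt d$, so that $\cT(\theta)=\Phi(\theta m)+d\,\cT(\theta')$. If the vertex $1$ is ordinary, then with $\zeta=R_{11}/m-1$,
\begin{equation}\label{eq:F}
F_1(\theta)=\Phi(\theta m(1+\zeta))+\Phi\Bigl[\theta'(1+\zeta)\sum_{y\in S_1}R^1\f e_y\Bigr].
\end{equation}
Always $F_y(\theta)\le C\theta^2\le N^{o(1)}\cT(\theta)$, so events of probability $N^{-c}$ may be ignored. In particular we may treat $S_1$ as a spread list, independent of $R^1$. Apply Lemma \ref{lem:add} to $R^1$ and $\theta'$. By Lemma \ref{lem:conc}(ii), $M_j$ equals $\mu_j(\theta')$ up to $N^{-c}\theta^{2j}$ in $L^2$. Thus
\begin{equation}\label{eq:mu2}
\mu_2(\theta)\le C\bigl(\Phi(\theta m)^2+d^2\mu_1(\theta')^2+d\mu_2(\theta')\bigr)+N^{-c}\cT(\theta)^2 .
\end{equation}
For bounded $\zeta$ we have $\Phi((1+\zeta)x)=\Phi(x)+\zeta x\Phi'(x)+O(\zeta^2\Phi(x))$, and $|x\Phi'(x)|\le C\Phi(x)$. Express $\zeta$ by the first formula of \eqref{eq:cavity}, truncated at a large constant. Given $\G-1$ and the event $y\in S_1$, its mean and second moment are $O(1/d)$, by the expansion leading to \eqref{eq:mom}. So \eqref{eq:add2} gives
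\begin{equation}\label{eq:mu1}
\mu_1(\theta)=\bigl(\Phi(\theta m)+d\mu_1(\theta')\bigr)\bigl(1+O(1/d)\bigr)+O\bigl(d^2\mu_2(\theta')/N+N^{-c}\cT(\theta)\bigr).
\end{equation}

For $\theta\le1/L$ we have $\mu_1=(1+o(1))\cT$ by \eqref{eq:sc}, and $\mu_2\le C\cT^2$. Any admissible $\theta$ is reached from this range in $O(L/\log L)=o(d)$ steps $\theta'\mapsto\theta$. As long as $\mu_1\le2\cT$, the bound $\mu_2\le C_1\cT^2$ propagates by \eqref{eq:mu2}, if $C_1$ is large. By \eqref{eq:mu1} and $\cT\le CN/d^2$, each step then increases $|\mu_1/\cT-1|$ by $O(1/d)$. Hence $\mu_1=(1+o(1))\cT$ and $\mu_2\le C_1\cT^2$ throughout.

Now \eqref{eq:F}, \eqref{eq:add2} and Chebyshev's inequality give $F_1/\cT\to1$ in probability. To conclude, apply Lemma \ref{lem:conc}(ii) to $\sum_y\chi(F_y/\cT)$, with $\chi(x)$ equal to $x$, $x^2$ and $(x-1)^2/(1+(x-1)^2)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:add}]
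Let $\Theta(x)=\sqrt{1+x^2}-1\le C\Phi(x)$. The function $\Phi$ is convex and doubling, and $\Phi(x+y)\le\Phi(x)+y\Phi'(x)+C\Phi(y)$. After centring, it follows that for independent variables $\zeta_i$,
\begin{equation}\label{eq:type}
\E\,\Phi\Bigl(\sum\zeta_i\Bigr)\le C\sum\E\,\Phi(\zeta_i)+C\Bigl(\sum\E\zeta_i\Bigr)^2 .
\end{equation}
The same holds for $\Theta$. Since $\norm{\E\,G\f e_{y_i}}^2\le C/N$, we get $\E\,\Phi[\theta f]\le CdM_1+Cd^2\theta^2/N$. Next, $|\Phi(x+y)-\Phi(x)|\le C\sqrt{\Phi(x)\Phi(y)}+C\Phi(y)$. With the Cauchy--Schwarz and Efron--Stein inequalities this gives \eqref{eq:add1}.

For \eqref{eq:add2}, add the columns one at a time and use, entry by entry,
\[
\Phi(x+y)-\Phi(x)-\Phi(y)=y\Phi'(x)+x(\Phi'(y)-py)+O(\Theta(x)\Theta(y)).
\]
This holds because the remainder vanishes to second order on both axes and the derivatives of $\Phi$ of order at least two are bounded. Take $x=u\sum_{i<j}G\f e_{y_i}$ and $y=uG\f e_{y_j}$. For a fixed vector $g$ we have $\E\scal{G\f e_{y_i}}{g}^2\le C\norm g^2/N$. Hence the first two terms, summed over the entries, are $O(L^C\theta^2N^{-1/2})$ in $L^2$. The same bound holds for $\theta$ times their $u$-derivatives, and so for their suprema over $u$.

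In the last term we may take $u=C\theta$. By \eqref{eq:type} for $\Theta$ and the symmetry of $G$, its sum over the entries has expectation at most
\[
Cd\sum_v\bigl(\Phi[\theta G\f e_v]/N\bigr)^2+L^C\theta^4/N^2=CdM_2/N+L^C\theta^4/N^2 .
\]
Sum over $j$.
\end{proof}

\section{Resonant hubs and proof of Proposition \ref{pro:hubs}}\label{sec:hubs}

\subsection{The law of the resonant hubs}

Condition on $\G-h$, assumed to be good and to satisfy Proposition \ref{pro:llt}. Let $\Omega$ be its set of vertices of degree at most $D-2$. Then $h$ is a regular hub exactly when $S_h\subset\Omega$ and $D\le|S_h|\le C_0d$. In this case $R=R^h$, and the other hubs, their regularity and their energies are the same in $\G$ and in $\G-h$.

List $S_h$ in random order as $y_1,\dots,y_k$. Given $k$, the law of the list is at most $1+o(1)$ times that of independent uniform samples of $\Omega$. We can freeze up to half of the samples and apply Proposition \ref{pro:llt} to the others. Thus, for any interval $J$ with $|J|\ge1$ and any $f\ge0$,
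\begin{equation}\label{eq:W}
\E\Bigl[\f 1_{h\text{ regular},\,V_h\in J}\sum_{y\ne y'\in S_h}f(y,y')\Bigm|\G-h\Bigr]\le\frac{N^{C\eps}|J|}N\cdot\frac1{N^2}\sum_{y,y'}f(y,y').
\end{equation}
This includes functions of one vertex and constants. For two hubs we condition on $\G-h-h'$, and the bounds multiply. The same argument shows that repetitions among independent samples remain negligible under the condition $V_h\in J$.

Resonance means that $\Sigma_k$ lies in an interval of length $d\Lambda\Delta$ around $x_k=dE-k\bar g=-m(k-\alpha d)+O(1)$. The probability of $k$ is $(1+o(1))e^{-d}d^k/k!$, and consecutive values differ by a bounded factor. By both parts of Proposition \ref{pro:llt}, $h$ is resonant with probability $(1+o(1))\Lambda\Delta\varrho=(1+o(1))\Lambda/N$. The same computation for two hubs shows that $|X|/\Lambda\to1$.

Let $\pi$ be the law of the list conditioned on resonance. Proposition \ref{pro:llt} gives two further facts.
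\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} For every constant $\beta$, the length $k$ has $\pi$-probability at most $C_\beta e^{-\beta|k-\alpha d|}$.
\item\label{P2} Under $\pi$, the law of either half of the list is at most a constant times a mixture of laws of spread lists.
\end{enumerate}
To see \ref{P2}, let $\Sigma'$ be the sum of $R_{yy}-\bar g$ over that half. Jointly with $k$, its density with respect to uniform sampling is at most $Ce^{C|k-\alpha d|-\beta|x_k-\Sigma'|}$. For large $\beta$ this is at most $Ce^{-|k-\alpha d|}(e^{\beta\Sigma'}+e^{-\beta\Sigma'})$. The weights $e^{\pm\beta\Sigma'}$ have bounded expectation and define spread lists.

Now condition on $X$ and $\G-X$, and define $\Omega$ and $\pi$ from $\G-X$. This graph has the same matrix $R$ as $\G$. By the description above, $(S_h)_{h\in X}$ has law $\pi^{\otimes X}$, conditioned on no vertex of $\Omega$ becoming a hub. This condition holds when the $S_h$ are disjoint, which fails with probability $O(|X|^2d^2/N)$. So, up to $o(1)$ in total variation, \emph{the sets $S_h$, $h\in X$, are independent with law $\pi$}.

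\begin{lemma}[Tunnelling amplitudes]\label{lem:clt}
With high probability $\G-X$ has the following property. For independent samples of $\pi$, the variables $\hat T_{ij}=\scal{\f s_i}{R\f s_j}/\sigma$ satisfy $\E|\hat T_{12}|^p+\E|\hat T_{12}\hat T_{13}|^p\le C$, and any finitely many $\hat T_{ij}$, $i<j$, converge to independent standard Gaussians.
\end{lemma}

\begin{proof}
Put $f_i=R\f 1_{S_i}/(\sigma d)$, so that $\hat T_{ij}=\sum_{y\in S_j}f_i(y)$. Assume the conclusion of Proposition \ref{pro:profile} for $\theta=u/(\sigma d)$, $u=1,2$.

First let the lists be spread. If $\mu$ is the law of one sample, then $\norm{R\mu}\le CN^{-1/2}$. So $d\scal\mu{f_i}$ is bounded by $N^{o(1)}$ and has second moment at most $N^{-1+o(1)}$. All means are therefore negligible. Up to such a term, \eqref{eq:type} gives $\E[|\hat T_{12}|^p\mid S_1]\le C+C(d/N)\Phi[f_1]$. This is bounded in $L^2$ by \eqref{eq:add1}. Splitting each list into halves and using \ref{P2} gives the same $L^2$ bound under $\pi$. The moment estimates follow.

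Next let the lists be uniform in $\Omega$, with lengths $k_i=(\alpha_i+o(1))d$. By \eqref{eq:add2}, Chebyshev's inequality and \eqref{eq:var}, in probability
\[
\frac{k_j}N\,\Phi[uf_i]\to\frac p2u^2\,\frac{\alpha_i\alpha_j}{\alpha_c^2},\qquad u=1,2 .
\]
Vertices outside $\Omega$ contribute $o(1)$ here. Comparing $u=1$ with $u=2$ gives $(d/N)\Phi_*[f_i]\to0$. This is Lindeberg's condition. For $\hat f_i=f_i\f 1_{|f_i|\le1}$ it also gives
\[
\frac dN\sum_y|f_i(y)-\hat f_i(y)|\to0,\qquad\frac{k_j}N\norm{\hat f_i}^2\to\frac{\alpha_i\alpha_j}{\alpha_c^2}.
\]
If $g$ is a bounded function independent of $S_i$, then $(d/N)\scal{f_i}g$ is $O(d/(N\sigma))=o(1)$ in $L^2$. Hence $(d/N)\scal{\hat f_i}g\to0$. We use this with $g=\hat f_{i'}\f 1_\Omega$ and with $g(y)=(R_{yy}-\bar g)\f 1_\Omega(y)$.

Apply the multivariate central limit theorem to the $j$-th list, given the earlier ones. By induction on $j$, the $\hat T_{ij}$ and the sums $\Sigma_{k_i}$ of the lists converge jointly to independent Gaussians. The limit of $\hat T_{ij}$ has variance $\alpha_i\alpha_j/\alpha_c^2$.

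Finally consider $\pi$. By \ref{P1} we may fix lengths $k=\alpha d+O(1)$. Set aside $\lfloor\tau d\rfloor$ samples of each list, with $\tau$ a small constant. By Proposition \ref{pro:llt}, the remaining samples have density $\gamma_{\tau m^6}(x_k-\Sigma')/\gamma_{\alpha m^6}(x_k)+o(1)$ with respect to uniform sampling, where $\Sigma'$ is their sum. This is a bounded continuous function of $\Sigma'$, so it does not alter the limit law of their amplitudes. For these lengths, each half of a list has a density bounded independently of $\tau$. So the samples set aside contribute $O(\sqrt\tau)$ in probability. Let $\tau\to0$.
\end{proof}

\subsection{The non-resonant hubs}

\begin{lemma}\label{lem:outer}
For $1\le B\le N$, with probability at least $1-N^{C\eps}/B$,
\[
\norm{\wt R-R(\lambda)}_1\le\frac{B^2}\Delta,\qquad\norm{\wt R-R(\lambda)}_\HS\le\frac{B^2}{\Delta\sqrt\Lambda}.
\]
\end{lemma}

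\begin{proof}
Let $n(x)$ be the number of eigenvalues of $H^{(X)}$ within $x\Delta$ of $E$, for $1\le x\le c/\Delta$. We claim that there is a random variable $\Xi\ge1+\Delta|W|$ with $\E\,\Xi\le N^{C\eps}$ such that, for good graphs,
\begin{equation}\label{eq:count}
n(x)\le\Xi x,\qquad n(\Lambda/L^3)\le\Xi .
\end{equation}
The expected number of irregular hubs is at most $N^{C\eps}$. By interlacing we may delete them. Consider the Schur complement $\scal{\f s_h}{R(z)\f s_{h'}}-z\delta_{hh'}$ on the remaining hubs. Its eigenvalues decrease in $z$ with slopes between $1$ and $L^2$ in modulus. Write its value at $E$ as $\Delta(\diag(V)+P)$. Then $n(x)$ is at most the number of eigenvalues of $\diag(V)+P$ in $[-L^2x,L^2x]$.

Delete also the hubs with $|V_h|\le4L^2x$. By \eqref{eq:W} their expected number is at most $N^{C\eps}x$, and there are none if $x\le\Lambda/L^3$. On the rest, suppose that $\norm{(\diag(V)+P)\f v}\le L^2x\norm{\f v}$. Then $\f u=|V|^{1/2}\f v$ satisfies $\norm{|V|^{-1/2}P|V|^{-1/2}\f u}\ge\frac34\norm{\f u}$. As in the Birman--Schwinger bound, the number of remaining eigenvalues in the interval is therefore at most $2\sum P_{hh'}^2/|V_hV_{h'}|$, with the sum over regular non-resonant hubs. By \eqref{eq:W} and $\norm R_\HS^2\le CN$, this has expectation at most $N^{C\eps}$. Summing over dyadic $x$ proves \eqref{eq:count}.

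The matrix $\wt R-R(\lambda)$ has rank at most $|W|$, and its singular values exceed those of $\wt R$ by at most $C$. For the eigenvalues $\lambda'$ counted by $n(\Lambda/L^3)$, averaging over $\lambda$ gives $\sum\Delta/|\lambda-\lambda'|\le\Xi B/\sqrt\Lambda$ outside an event of probability $CL/B$. By \eqref{eq:count}, the other eigenvalues contribute at most $CL\Xi/\Delta$ to the trace norm, and at most $CL^3\Xi/(\Lambda\Delta^2)$ to the squared Hilbert--Schmidt norm. The lemma follows on the event $\Xi\le B/L^4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:hubs}]
Apply Lemma \ref{lem:outer} with $B=N^{C\eps}$, and note that $\norm{R(\lambda)-R}\le C\sqrt\Lambda\Delta$. With high probability, $\norm{\wt R-R}_\HS^2\le N^{1+C\eps}/\Lambda$, and in particular $\Delta\norm{\wt R}=o(1)$. Condition on $X$, $\G-X$ and $\lambda$, and sample the $S_h$ independently from $\pi$. By \ref{P2}, $\E\xi_h^2\le N^{C\eps}/\Lambda$.

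Write $T=T^0+T^1$ with $T^0=(\sigma/\Delta)\hat T$ off the diagonal. By \ref{P2}, $\E(T^1_{ij})^2\le N^{C\eps}/\Lambda\le\Lambda^{-1+\delta/8}$. So Lemma \ref{lem:clt} gives \ref{A2}. By Markov's inequality, with probability $1-CK^{-c}$ we have on $X_K$
\[
\sum|T^0_{ij}|^p\le K^{2+\delta/8},\qquad\sum_h\sum_{i\ne j}|T^0_{ih}T^0_{hj}|^p\le K^{3+\delta/8},\qquad\norm{T^1}_\HS^2\le K^{1+\delta/4}.
\]
We bound $\ell^2$-norms by $\ell^p$-norms. The terms of the triple sum in \eqref{eq:T} that contain $T^1$ are at most $C\norm{T^1}_\HS^2(\norm{T^0}_\HS^2+\norm{T^1}_\HS^2)$. For $p$ close to $2$ this gives \ref{A1}.

Next,
\[
\Delta a_h=O(\sqrt\Lambda\Delta)+\frac1d\sum_{y\ne y'\in S_h}R_{yy'}+\scal{\f s_h}{(\wt R-R(\lambda))\f s_h}.
\]
By \ref{P2} and the trace norm bound, the last two terms have first absolute moments at most $N^{C\eps}\Delta$. Hence $\E\sum_h\min(1,a_h^2/\Lambda^2)\le N^{C\eps}$, which gives \ref{A3}.

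With high probability, $|(R^2)_{yy'}|\le N^{-1/4}$ for all distinct $y,y'\in\bigcup_hS_h$. By \eqref{eq:sc}, \ref{P1}, \ref{P2} and Chernoff's bound, the probability that $d^{-1}\sum_{y\in S_h}(R^2)_{yy}$ deviates by a fixed constant from $\alpha m^2/(1-m^2)=1/Z-1$ is smaller than any power of $N$. Thus $\norm{Z\Psi_0^*\Psi_0-1}=o(1)$.

Finally, each row of $R$ has at most $Cd^2$ entries larger than $1/d$ in modulus. By \ref{P2} and a union bound, with high probability no $S_h$ contains the positions of five such entries of one row. Then $\norm{R\f s_h}_\infty\le Cd^{-1/2}$.
\end{proof}

\section{Decoupling of the energies and proof of Proposition \ref{pro:dec}}\label{sec:dec}

Put $J=[-\Lambda/2,\Lambda/2]$ and $\omega=N^{-20\kappa}$. By \eqref{eq:W} and averaging over $\Lambda$, we can choose $\Lambda$ with the following property. In both $\G$ and $\G-1$, the expected number of regular hubs with energy within $\omega$ of $\partial J$ is at most $\Lambda^{-19}$.

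The distance between two values of $\cQ$ is defined to be $1$ if the sets $X$ differ. Otherwise it is the largest difference of entries, capped at $1$. Fix a vertex $h$, and let $\cQ+u$ denote $\cQ$ with $V_h$ increased by $u$.

\begin{lemma}[Translation invariance]\label{lem:shift}
With the supremum taken over $1$-Lipschitz $f$ with values in $[0,1]$,
\[
\frac1\Lambda\int_0^\Lambda\sup_f\Bigl|\E\bigl[f(\cQ+u)\f 1_{h\in X,\,V_h+u\in J}\bigr]-\E\bigl[f(\cQ)\f 1_{h\in X,\,V_h-u\in J}\bigr]\Bigr|\,du\le\frac{\Lambda^{-6}}N .
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{pro:dec}]
Let $P_h$ be the operator that resamples $V_h$ uniformly in $J$ when $h\in X$. It preserves the class of test functions. Apply Lemma \ref{lem:shift} to $f$ and to $f(\cdot-u)$, and integrate over $u$. This gives $|\E P_hf-\E f|\le2\Lambda^{-6}/N$. Telescoping over the $N$ vertices shows that the two laws in the proposition have Wasserstein distance at most $2\Lambda^{-6}$. An optimal coupling has the required property.
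\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:shift}]
Fix $u\in(0,\Lambda)$. In this proof $R$ and $\wt R$ refer to $\G-h$. They agree with the matrices for $\G$ when $h$ is regular and resonant, respectively.

\emph{Step 1: adding edges.} Write $\G-h$ as the union of an Erd\H{o}s--R\'enyi graph $\G^0$ and an independent Poisson process of edges, with intensity $N^{-5/4}$ on each ordered pair of distinct vertices. Let $R^0$ be the matrix $R$ for $\G^0$. With very high probability $R-R^0$ has rank $O(N^{3/4})$, so that
\begin{equation}\label{eq:R0}
\norm{R-R^0}_1+\norm{R-R^0}_\HS^2\le CN^{3/4}.
\end{equation}
Choose $\theta$ with $\theta^2=N^{0.51+o(1)}$ and $\theta m^{r+1}d^{-r/2}=1$ for some integer $r$. Then $4\cT(\theta)-\cT(2\theta)\ge c\cT(\theta)$. Put
\[
U_y=\{v:N^{-\eps}\le\theta|R^0_{vy}|\le N^\eps\},
\]
and call $y$ \emph{rich} if $|U_y|\ge\theta^2N^{-3\eps}$. By Proposition \ref{pro:profile} and \eqref{eq:R0}, with probability $1-3N^{-1/6}$ all but $o(N)$ vertices satisfy $\Phi_*[\theta R^0\f e_y]\ge\theta^2N^{-o(1)}$. The entries outside $U_y$ contribute at most $C\theta^2N^{-(2-p)\eps}$ to this sum. So all these vertices are rich.

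Let $y_0$ be the smallest rich element of $S_h$. For $v$ uniform in $U_{y_0}$ and $v'\ne v$ uniform in $\G-h$, let $\bar\chi$ be the mean of
\[
\chi(v,v')=\frac{(R^0_{vy_0})^2}{d\Delta}\cdot\frac{R^0_{v'v'}}{d-R^0_{vv}R^0_{v'v'}} .
\]
We have $|\chi|\le N^{-0.01+3\eps}$. With very high probability the diagonal of $R^0$ has average $m+o(1)$, and then $\bar\chi\ge N^{-0.01-3\eps}$. Form $\G'$ by adding to $\G$ independent samples $(v_i,v_i')$, $i\le\ell=\lfloor u/\bar\chi\rfloor$, of this random edge. If $y_0$ does not exist or the lower bound on $\bar\chi$ fails, put $\G'=\G$.

Given $\G^0$ and $S_h$, the number $n$ of Poisson points with first coordinate in $U_{y_0}$ has mean $\bar n\ge N^{1/4}$. Adding $\ell$ points multiplies the density of the process by $n(n-1)\cdots(n-\ell+1)/\bar n^\ell$. With very high probability under either law, this is $1+O(\ell L/\sqrt{\bar n})$. Hence for any $F$ with values in $[0,1]$,
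\begin{equation}\label{eq:lr}
\E F(\G',\lambda)=(1+O(N^{-1/10}))\,\E F(\G,\lambda)+O(N^{-10}).
\end{equation}

\emph{Step 2: the response.} Call an event \emph{negligible} if its probability is $O(\Lambda^{-7}/N)$. Let $\mathcal B$ be the event that $h$ is regular and $|V_h|\le\Lambda^2$. We write $x\prec y$ if $\mathcal B\cap\{x>N^{C\kappa}y\}$ is negligible. By \eqref{eq:W}, on $\mathcal B$ we may discard any event of probability at most $\Lambda^{-11}$ that is determined by $\G^0$, $\G-h$ and $\lambda$. Freezing half of $S_h$ shows that on $\mathcal B$ the absence of a rich neighbour is negligible. Lemma \ref{lem:outer} gives $\norm{\wt R-R}_1\prec N^{1/2}$.

By the symmetry of $R^0$, each vertex belongs to at most $C\theta^2N^{2\eps}$ sets $U_y$. So for every $v$,
\[
\frac1N\sum_{y\text{ rich}}\frac{\f 1_{v\in U_y}}{|U_y|}\le\frac{N^{C\eps}}N .
\]
Thus, when we apply \eqref{eq:W}, each $v_i$ may be treated as a uniform vertex at the cost of a factor $N^{C\eps}$. It may also be treated as independent of $\G-h$ and of any one element of $S_h\setminus\{y_0\}$.

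Let $Y$ be the list of the $2\ell$ endpoints. Define $\f r\in\mathbb R^Y$ by $\f r(v_i)=R^0_{v_iy_0}$ and $\f r(v_i')=0$. Then $\norm{\f r}^2\le N^{C\eps}\Lambda\Delta$. Put $\mathcal Z=\norm{R_{YS_h}-\f r\f e_{y_0}^*}_\HS^2$. The entries $(v_i,y_0)$ contribute on average at most $\ell\norm{(R-R^0)\f e_{y_0}}^2/|U_{y_0}|$ to $\mathcal Z$, and every other entry contributes at most $N^{-1+C\eps}$. By \eqref{eq:R0} and \eqref{eq:W}, for any interval $J'$ with $|J'|\ge1$,
\begin{equation}\label{eq:Z}
\E\bigl[\mathcal Z\,\f 1_{h\text{ regular},\,V_h\in J'}\bigr]\le N^{-3/4+C\kappa}|J'|/N .
\end{equation}

Let $S$ be the union of $S_h$ and the neighbourhoods of the resonant hubs of $\G-h$. On $\mathcal B$, up to a negligible event, these neighbourhoods are disjoint from $S_h$, and the added edges are new. Their endpoints are distinct and have degree at most $D-3$ in $\G-h$. So $\G$ and $\G'$ have the same hubs and the same regular hubs. Markov's inequality gives
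\begin{equation}\label{eq:generic2}
\norm{G_{YY}-\diag(R^0)_{YY}}\prec\ell N^{-1/4},\qquad\norm{G_{YS}-\f r\f e_{y_0}^*}\prec N^{-3/8},\qquad\norm{G_{\cdot Y}}\prec\sqrt\ell
\end{equation}
for $G=R$. Here we used \eqref{eq:R0}, \eqref{eq:Z}, and the fact that, given $v_i$, the mean of $R_{v_iv_j}^2$ is at most $C/|U_{y_0}|$.

The bounds \eqref{eq:generic2} also hold for $G=\wt R$. The last one follows from $\norm{\wt R}_\HS^2\prec N$. For the first two, the restriction of $\wt R-R$ to $Y\cup S$ has norm at most
\[
\sum_{x\in Y\cup S}|\wt R-R|_{xx}\prec\ell N^{-1/2},
\]
where $|\cdot|$ is the operator absolute value. For the neighbours of a resonant hub $h'$ of $\G-h$, this uses \eqref{eq:W} for $h'$; deleting $h'$ changes neither $R$ nor $\wt R$.

Let $\mathcal J$ be the adjacency matrix of the added edges, and use primes for quantities of $\G'$. For $G\in\{R,\wt R\}$, Woodbury's identity reads
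\begin{equation}\label{eq:wood}
G'-G=G_{\cdot Y}\bigl(\sqrt d\,\mathcal J-G_{YY}\bigr)^{-1}G_{Y\cdot}.
\end{equation}
Insert \eqref{eq:generic2} and invert the $2\times2$ blocks. This gives
\[
\Bigl\lVert(G'-G)_{SS}-d\Delta\sum_i\chi(v_i,v_i')\,\f e_{y_0}\f e_{y_0}^*\Bigr\rVert\prec N^{-5/8},\qquad\norm{(G'-G)_{\cdot S}}\prec N^{-1/5}.
\]
By Chebyshev's inequality, $|\sum_i\chi(v_i,v_i')-u|\prec N^{-0.005}$. Since $\kappa$ is small, $V_h$ increases by $u$ up to an error at most $\omega$. The energies of the other resonant hubs move by at most $\omega$, so by the choice of $\Lambda$ they stay resonant.

By \eqref{eq:wood}, the energy of any other regular hub $h'$ moves by at most $\Delta^{-1}\norm{R_{YS_{h'}}}_\HS^2$. Given $\G-h$, this is on average at most $\ell N^{-1/2+C\kappa}$. Moreover $\sum_{h'}1/\operatorname{dist}(V_{h'},J)\prec1$, by \eqref{eq:W} and the choice of $\Lambda$. So the event that one of these hubs becomes resonant is negligible. Therefore, on $\mathcal B$ and outside a negligible event,
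\begin{equation}\label{eq:response}
|V_h'-V_h-u|\le\omega,\qquad\text{and}\qquad\operatorname{dist}(\cQ',\cQ+u)\le\omega\ \text{ if }h\in X\cap X' .
\end{equation}

\emph{Step 3: no inflow from far away.} Suppose that $h\in X'$ but $\mathcal B$ fails. Then $h$ is regular in $\G$ and $|V_h|>\Lambda^2$. By \eqref{eq:lr} we may assume that $\G'$ is good. All new edges and new hubs lie in $Y$. Hence $R'-R=R_{\cdot Y}\mathcal XR_{Y\cdot}$ for some matrix $\mathcal X$ supported on $Y\setminus W$. Multiplying on both sides by $E-H^{(W)}$ shows that $\norm{\mathcal X}\le L^C$. Therefore
\[
|V_h'-V_h|\le L^C\Delta^{-1}(\norm{\f r}^2+\mathcal Z),
\]
which forces $\mathcal Z\ge L^{-C}\Delta|V_h|$. Apply \eqref{eq:Z} on dyadic ranges of $|V_h|$. The probability of this event is at most $N^{-5/4+C\kappa}$, which is negligible.

By \eqref{eq:response} and Step 3, the events $\{h\in X,\,V_h+u\in J\}$ and $\{h\in X',\,V_h'-u\in J\}$ coincide up to a negligible event, unless $h$ is regular and $V_h$ or $V_h+u$ is within $\omega$ of $\partial J$. The first possibility is negligible by the choice of $\Lambda$. The second is negligible on average over $u$. The lemma now follows from \eqref{eq:response} and \eqref{eq:lr}, because $\P(h\in X)\le2\Lambda/N$.
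\end{proof}

\appendix
\section{The spectral gap of the graph without hubs}\label{app}

We prove Lemma \ref{lem:gap}; a closely related estimate appears in \cite{ADK23}. The statements on degrees follow from Bennett's inequality, and from Markov's inequality for a high moment of the number of vertices of large degree. The largest eigenvalue of $H^{(W)}$ is at least the average degree of $\G-W$ divided by $\sqrt d$.

Let $\underline H=H-\sqrt d\,\f 1\f 1^*/N$, and let $E_1\in(2,E_c)$ be the energy with $\alpha(E_1)=\alpha_c-\eps/2$. By interlacing it suffices to show that $\underline H^{(W)}<E_1$. We use \cite[Proposition 6.1]{ADK19}: for $d\asymp\log N$, with very high probability,
\[
\pm\underline H\le1+\diag(|S_x|/d)+o(1)
\]
as quadratic forms. Let $\tau$ be a small constant, $U=\{x:|S_x|>(1+\tau)d\}$ and $U'=U\setminus W$. Then $\norm{\underline H}\le C$ and $\norm{\underline H^{(U)}}\le2+2\tau<E_1$. It remains to show that the Schur complement
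\[
E_1-\underline H_{U'U'}-\sum_{j\ge0}E_1^{-j-1}\,\underline H_{U'U^c}\bigl(\underline H^{(U)}\bigr)^j\underline H_{U^cU'}
\]
is positive. For a large constant $r$, the terms with $j>r$ have total norm at most $\tau$. With very high probability $|U|\le N^{1-c}$. So in the other terms we may replace $\underline H$ by $H$, at a cost $L^C|U|/N=o(1)$.

With very high probability, each ball of radius $r+2$ contains $O(1)$ vertices of $U$ and becomes a tree after $O(1)$ edges are removed. Indeed, the expected number of connected subgraphs of bounded size with $k$ vertices in $U$, or with $k$ surplus edges, is at most $N^{1-ck+o(1)}$. Consequently $\norm{H_{U'U'}}=O(d^{-1/2})$, and each vertex of $U$ is joined to $U$ by $O(1)$ nonbacktracking walks of length at most $r+2$.

The $j$-th term counts walks that leave $U'$, take $j$ steps in $U^c$, and return to $U'$. Classify them by the nonbacktracking reduction of the inner $j$ steps. Each reduction arises from $O(d^{j/2})$ walks, so the nontrivial reductions contribute $O(1/d)$ to each row sum. The same holds for trivial reductions with distinct endpoints in $U'$. The remaining walks contribute only to the diagonal, and their total is at most
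\[
\frac Dd\sum_{j\ge0}\frac1{j+1}\binom{2j}j(1+\tau)^jE_1^{-2j-1}\le(\alpha_c-\eps)\,m(E_1)+O(\tau).
\]
Since $E_1=(\alpha_c-\eps/2)\,m(E_1)$, the Schur complement is positive for small $\tau$. \qed

\end{document}
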